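\documentclass[a4paper,12pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{amssymb,mathrsfs}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\ind}{\mathbf{1}}
\newcommand{\pr}{\mathbb{P}}
\newcommand{\ex}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Annihilating walkers go their separate ways}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the scaling limit of balanced two-type annihilating random walks on $\Z^d$, $d \le 3$, with arbitrary positive jump rates. It is the unique solution of a two-phase Stefan problem started from white noise, and it is not Gaussian unless the rates are equal. In the critical dimension $d = 4$ we derive the law of mass action for arbitrary positive rates, and we identify the scaling limit for equal rates.
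\end{abstract}

\maketitle

\section{\uppercase{Introduction}}
\label{sec:intro}

Consider particles of two types, $A$ and $B$, which move independently on $\Z^d$. An $A$-particle jumps to each neighbouring site at rate $a > 0$, and a $B$-particle does so at rate $b > 0$. Particles of the same type ignore each other. When a particle jumps to a site occupied by the opposite type, it disappears together with one of the particles found there. We write $A_t(x)$ and $B_t(x)$ for the numbers of particles of each type at site $x$ at time $t$, so that $A_t(x) B_t(x) = 0$.

Throughout the paper the variables $\xi(x) = A_0(x) - B_0(x)$ are independent and identically distributed, with mean zero, variance $v > 0$ and a finite eighth moment. This covers two Poisson fields of equal intensity, as well as one particle of a uniformly random type at each site. The two types then have the same density
\[
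 \rho_t = \ex A_t(0) = \ex B_t(0) .
\]
A cube of side $\sqrt{t}$ initially holds a surplus of about $t^{d/4}$ particles of one type. Since~\cite{oz,tw} it has been expected that for $d < 4$ only this surplus is left at time $t$, so that space splits into large regions, each inhabited by a single type. The problem is to describe this random pattern. In other words, we ask for the limit, as $T \to \infty$, of the measures
\[
 A^T_t = T^{-d/4} \sum_{x \in \Z^d} A_{T t}(x) \delta_{x / \sqrt{T}} , \qquad B^T_t = T^{-d/4} \sum_{x \in \Z^d} B_{T t}(x) \delta_{x / \sqrt{T}} .
\]
We use the vague topology for measures. The initial surplus $W^T = A^T_0 - B^T_0$ converges in law, in the Sobolev space $H^{-d}_{\mathrm{loc}}(\R^d)$, to the white noise $W$ with $\ex \langle W, f \rangle^2 = v \int f^2$.

The answer involves the function $\ph(u) = a u^+ - b u^-$ and the two-phase Stefan problem with no latent heat,
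\begin{equation}
\label{eq:stefan}
 \partial_t u = \Delta \ph(u) , \qquad u(0, \cdot) = W .
\end{equation}
A locally H\"older continuous function $u$ on $(0, \infty) \times \R^d$ is said to be an \emph{admissible solution} of~\eqref{eq:stefan} if there is $\gamma < 1$ such that $t^\gamma |u(t, x)| / (1 + |x|)$ is bounded on $(0, n] \times \R^d$ for every $n$, and if
\begin{equation}
\label{eq:weak}
 \langle u(t, \cdot), f \rangle = \langle W, f \rangle + \int_0^t \langle \ph(u(s, \cdot)), \Delta f \rangle ds
\end{equation}
for all $t > 0$ and $f \in C_c^\infty(\R^d)$.

\begin{theorem}
\label{thm:main}
Let $d \le 3$ and $a, b > 0$. With probability one, problem~\eqref{eq:stefan} has exactly one admissible solution $u$. As $T \to \infty$, the finite-dimensional distributions of $(A^T_t, B^T_t)_{t > 0}$ converge to those of
\[
 \bigl(u^+(t, x) dx, \, u^-(t, x) dx\bigr)_{t > 0} ,
\]
jointly with the convergence of $W^T$ to $W$.
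\end{theorem}

\begin{corollary}
\label{cor:density}
Let $d \le 3$ and $a, b > 0$. There is a constant $c_d(a, b) \in (0, \infty)$, which does not depend on the initial law, such that
\[
 \lim_{t \to \infty} t^{d/4} \rho_t = \ex u^+(1, 0) = c_d(a, b) \sqrt{v} .
\]
If $a \ne b$, then the random field $u$ is not Gaussian.
\end{corollary}

\begin{remark}
The case $a = b$ is due to Bramson and Lebowitz. They proved in~\cite{bl91} that $\rho_t$ is of order $t^{-d/4}$ for $d \le 4$ and of order $1/t$ for $d \ge 4$, and in~\cite{bl01} they obtained the scaling limit for $d \le 3$. For equal rates~\eqref{eq:stefan} is the heat equation, the field $u$ is Gaussian, and $c_d(a, a) = (2 \pi)^{-1/2} (8 \pi a)^{-d/4}$.

Their arguments need the two types to move in the same way. For $a \ne b$ the same exponents have been conjectured (see the introduction of~\cite{jjls}), and a field-theoretic calculation in~\cite{lc} predicts a modified amplitude. Cabezas, Rolla and Sidoravicius~\cite{crs} proved that $\rho_t \ge c / t$, and Johnson, Junge, Lyu and Sivakoff~\cite{jjls} proved that $\rho_t \ge c (t \log t)^{-d/4}$ when $d \le 3$. More is known about the parking model, in which $b = 0$; see~\cite{jjls} and the recent work of Bou-Rabee and Panagiotis~\cite{bp}. For two mobile types with different rates, we know of no published description of the limit, even for $d = 1$.

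The equation in~\eqref{eq:stefan} is familiar as a fast reaction limit, both for differential equations~\cite{dhmp} and for particle systems~\cite{dfpv}. In these works the initial datum is a function. Here it is only a distribution, and the pattern is created entirely by fluctuations.
\end{remark}

In dimension four the reaction and the diffusion act on the same time scale, and the two types coexist. Let $p_t(x)$ be the heat kernel of the lattice Laplacian $\Delta f(x) = \sum_{|e| = 1} (f(x + e) - f(x))$, and let
\begin{equation}
\label{eq:green}
 G_h(x) = \int_0^h p_s(x) ds , \qquad g(h) = G_h(0) .
\end{equation}
We use the symbol $\Delta$ both on $\Z^d$ and on $\R^d$, and we write $Q_t = e^{t \Delta}$ for the heat semigroup on $\R^d$. For $d = 4$ we put $\kappa = (a + b) / g(\infty)$ and we consider the system
\begin{equation}
\label{eq:system}
 \partial_t \alpha = a \Delta \alpha - \kappa \alpha \beta , \qquad \partial_t \beta = b \Delta \beta - \kappa \alpha \beta .
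\end{equation}
An \emph{admissible solution} of~\eqref{eq:system} is a pair of smooth nonnegative random fields which solve it in $(0, \infty) \times \R^4$ and have the following properties. They grow at most linearly in $x$, locally uniformly in $t > 0$; the function $t \, \ex(\alpha + \beta)(t, x)$ is bounded; and $\langle (\alpha - \beta)(t, \cdot), f \rangle \to \langle W, f \rangle$ in probability as $t \to 0$, for every $f \in C_c^\infty(\R^4)$.

\begin{theorem}
\label{thm:four}
Let $d = 4$ and $a, b > 0$. Every sequence $T \to \infty$ has a subsequence along which $(W^T, A^T_t(dx) dt, B^T_t(dx) dt)$ converges in law to $(W, \alpha \, dx dt, \beta \, dx dt)$, where $(\alpha, \beta)$ is a strictly positive admissible solution of~\eqref{eq:system}.

If $a = b$, then any two admissible solutions with the same $W$ are almost surely equal. In this case the finite-dimensional distributions of $(A^T_t, B^T_t)_{t > 0}$ converge, jointly with $W^T$, to those of $(\alpha(t, x) dx, \beta(t, x) dx)_{t > 0}$, and
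\[
 \lim_{t \to \infty} t \rho_t = \ex \alpha(1, 0) > 1 / \kappa .
\]
\end{theorem}

The two theorems also determine what is seen on the scale of the distance between particles. For $d \le 3$ we write $\alpha = u^+$ and $\beta = u^-$.

\begin{corollary}
\label{cor:local}
Suppose that $d \le 3$, or that $d = 4$ and $a = b$. The positions of the $A$-particles and of the $B$-particles at time $T$, divided by $T^{1/4}$, converge in law to a pair of point processes which, given $W$, are independent homogeneous Poisson processes with intensities $\alpha(1, 0)$ and $\beta(1, 0)$.
\end{corollary}

\begin{remark}
For equal rates, convergence in dimension four to a limit with random concentrations was announced by Bramson and Lebowitz~\cite{bl91b,bl01}, but we are not aware of a published proof. For $d = 4$ and $a \ne b$ we do not prove uniqueness for~\eqref{eq:system}, so in this case we only obtain convergence along subsequences. We also have no closed formula for $c_d(a, b)$ when $a \ne b$.
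\end{remark}

\begin{remark}
Our starting point is the method used by Kwa\'snicki~\cite{k} for Fleming--Viot systems of two particles. He views the Green function of one particle as the occupation density of a pair released from the diagonal, and he applies this at the moment when the first of the two particles dies. We use the fact that the identity is insensitive to the speeds of the particles. Green functions of a pair were used earlier to derive reaction terms in kinetic limits, notably in~\cite{sznitman,hr}. The tracer in Lemma~\ref{lem:fluct} comes from~\cite{bl91,crs}, and Lemma~\ref{lem:unique} is a form of the comparison principle for the Barenblatt equation $\partial_t P = \ph(\Delta P)$, studied in~\cite{kpv}.
\end{remark}

Five sections follow. Section~\ref{sec:idea} explains the argument informally. In Section~\ref{sec:setup} we construct the system and bound its fluctuations. Section~\ref{sec:pairs} contains the estimates for pairs of particles, and Section~\ref{sec:limits} turns them into equations for the limit points. Uniqueness, and with it all the results stated above, is proved in Section~\ref{sec:unique}.

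\section{\uppercase{Idea of the proof}}
\label{sec:idea}

Annihilation does not change the difference $A_t - B_t$, and the drift of this difference is $\Delta (a A_t - b B_t)$. Limiting densities $\alpha$ and $\beta$ should therefore satisfy
\[
 \partial_t (\alpha - \beta) = \Delta (a \alpha - b \beta) .
\]
For $a \ne b$ this is not a closed equation. It becomes~\eqref{eq:stefan} as soon as we know that $\alpha \beta = 0$. On the lattice this property takes the following form.

\begin{proposition}
\label{prop:overlap}
If $d \le 3$, then
\[
 \lim_{\delta \to 0^+} \limsup_{t \to \infty} \, t^{d/2 - 1} \int_{2t}^{3t} \ex \bigl(A_s(0) \, (p_{\delta t} * B_s)(0)\bigr) ds = 0 .
\]
\end{proposition}

The proof is given in Section~\ref{sec:pairs}. Here we only describe the reason. Let $h = \delta t$. As a function of two variables, the truncated Green function satisfies
\[
 (a \Delta_x + b \Delta_y) G_h(x - y) = (a + b) \bigl(p_h(x - y) - \ind_{\{x = y\}}\bigr) .
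\]
Follow an $A$-particle and a $B$-particle until one of them dies. Before that time the pair stays off the diagonal, so the indicator plays no role. Summation of Dynkin's formula over all pairs gives
\begin{equation}
\label{eq:heuristic}
 (a + b) \int_{2t}^{3t} \ex \bigl(A_s(0) \, (p_h * B_s)(0)\bigr) ds = g(h) (\rho_{2t} - \rho_{3t}) + \text{error} .
\end{equation}
The first term on the right comes from pairs which annihilate each other. The error comes from the remaining pairs. For a single particle, the sum of $G_h$ over all the others is about $h \rho_t$, so the error should be small compared to $t \rho_t^2$ when $\delta$ is small.

Suppose that $\rho_t$ is of order $t^{-d/4}$. For $d \le 3$ the term $g(h) \rho_t$ is negligible compared to $t \rho_t^2$, and we arrive at Proposition~\ref{prop:overlap}. For $d = 4$ the two quantities are comparable, and~\eqref{eq:heuristic} says that annihilations occur at rate $\kappa \alpha \beta$. The same identity supplies the bound on $\rho_t$ that we have just assumed: if $\rho_t$ were much larger than the fluctuations $t^{-d/4}$, both types would be present everywhere, and the left-hand side would be too large.

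There remains the singular initial condition. The solution $u(t, x)$ has size $t^{-d/4}$, which is integrable at $t = 0$ exactly when $d < 4$. Thus the difference of two solutions is the Laplacian of a continuous function which vanishes at time zero, and to this function we apply the maximum principle.

\section{\uppercase{Us and them}}
\label{sec:setup}

From now on $d \le 4$. After a linear change of time we may, and do, assume that
\[
 a + b = 1 .
\]
The letter $C$ stands for constants which depend on $d$, $a$, $b$ and the law of $\xi(0)$. Further dependence is indicated by a subscript or stated explicitly. For random variables, $\|\cdot\|_k$ is the norm in $L^k(\pr)$.

We use the construction from Section~2 of~\cite{crs}. Every particle $i$ is given an independent random walk $X_i(s)$, $s \ge 0$, with generator $a \Delta$ or $b \Delta$ according to its type, and an independent rank, uniform in $[0, 1]$. A particle which jumps to a site occupied by the opposite type is annihilated together with the particle of highest rank at that site. We denote by $\tau_i$ the time at which $i$ is annihilated, and we say that $i$ is \emph{alive} at times $s < \tau_i$. The walk $X_i$ continues after $\tau_i$. Each $\tau_i$ is a stopping time of the filtration $\F_s$ generated by $\xi$, the ranks, and the walks up to time $s$.

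The following facts are taken from the same section of~\cite{crs}. The construction is well defined and commutes with translations. Probabilities of local events are limits of the corresponding probabilities for the finite systems obtained by deleting the particles which start outside a large box. The two types have a common density $\rho_t$, and $\rho_s - \rho_t$ is the mean number of annihilations at a given site during $(s, t]$. In particular, $\rho_t$ is nonincreasing.

By \emph{mass transport} we mean the identity $\sum_y F(0, y) = \sum_y F(y, 0)$, valid for nonnegative $F$ such that $F(x + z, y + z) = F(x, y)$.

Let $w_t(x) = e^{-|x| / \sqrt{t}}$. Suppose that a process $Z$ jumps to each of its neighbours at a common predictable rate not exceeding one. If $Z'$ is a coordinate of $Z$, then $\exp(\lambda Z'(s) - 2 s (\cosh \lambda - 1))$ is a supermartingale. Consequently,
\begin{equation}
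\label{eq:exp}
 \ex \exp\bigl(k |Z(s) - Z(0)| / \sqrt{t}\bigr) \le C_k \qquad \text{for $t \ge 1$, $0 \le s \le k t$.}
\end{equation}
Splitting a path at its midpoint and using~\eqref{eq:exp} together with $p_s(x) \le p_s(0) \le C s^{-d/2}$, we get the standard bound
\begin{equation}
\label{eq:heat}
 p_s(x) \le C_\eps t^{-d/2} w_t(x) \qquad \text{for $t \ge 1$, $\eps t \le s \le t / \eps$.}
\end{equation}

\begin{lemma}
\label{lem:fluct}
Let $t \ge 1$, $0 \le s \le t$ and $|f| \le w_t$. If $F = \sum_x f(x) A_s(x)$ or $F = \sum_x f(x) B_s(x)$, then
\[
 \|F - \ex F\|_8 \le C t^{d/4} .
\]
\end{lemma}

\begin{proof}
It is enough to consider finitely supported $f$ and finite systems, with $C$ independent of the box. Indeed, the variables $F$ for the finite systems converge in law. The asserted bound then makes them uniformly integrable, and Fatou's lemma applies. A general $f$ is handled by truncation.

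\emph{Step 1.} Compare two finite systems with the same walks and ranks, one of which initially has one additional particle. We claim that at all times their sets of living particles differ by exactly one particle. Suppose that the additional particle is currently $i$, and that it lives in the first system. Only two kinds of jumps can change this.

If $i$ jumps to a site occupied by the opposite type and is annihilated with $j$, then $j$ becomes the additional particle, in the second system. Suppose now that a particle $j$ of the opposite type jumps to the site of $i$, and that $i$ has the highest rank there. In the second system $j$ either survives, and becomes the additional particle, or it is annihilated with another particle $i'$, which becomes the additional particle in the first system. This proves the claim.

In each case the position $Z$ of the additional particle changes only when that particle jumps. Thus $Z$ jumps to each neighbour at a common predictable rate, equal to $a$ or $b$, and~\eqref{eq:exp} holds for $Z$, conditionally on $\xi$.

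\emph{Step 2.} Let $F^x$ be the value of $F$ after the particles which start at $x$ are deleted. We delete them one at a time. By Step~1, each deletion changes $F$ by at most $w_t(Z(s)) \le w_t(x) \exp(|Z(s) - x| / \sqrt{t})$, where $Z$ is the corresponding process, started at $x$. Minkowski's inequality, applied conditionally on $\xi$, gives
\[
 \|F - F^x\|_8 \le C \|\xi(0)\|_8 \, w_t(x) .
\]
The data attached to different starting sites (the value of $\xi$, the walks and the ranks) are independent. Reveal them site by site, and let $D_x$ be the resulting martingale differences of $F$. Since $F^x$ does not depend on the data at $x$, we have $\|D_x\|_8 \le 2 \|F - F^x\|_8$. By Burkholder's inequality,
\[
 \|F - \ex F\|_8^2 \le C \Bigl\| \sum_x D_x^2 \Bigr\|_4 \le C \sum_x \|D_x\|_8^2 \le C \sum_x w_t(x)^2 \le C t^{d/2} . \qedhere
\]
\end{proof}

For $t \ge 1$ we define
\[
 Y_t(x) = t^{-d/2} \sum_y w_t(x - y) (A_t(y) + B_t(y)) , \qquad m_t = \rho_t + t^{-d/4} .
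\]
The triangle inequality and Lemma~\ref{lem:fluct} show that
\begin{equation}
\label{eq:y}
 Y_t(x) \le e^{|x - y| / \sqrt{t}} \, Y_t(y) , \qquad \|Y_t(x)\|_8 \le C m_t .
\end{equation}
Furthermore, by~\eqref{eq:heat},
\begin{equation}
\label{eq:free}
 \sum_{j : \, \tau_j > t} \pr(X_j(s) = x \mid \F_t) \le C Y_t(x) \qquad \text{for $2 t \le s \le 5 t$.}
\end{equation}

\section{\uppercase{Just the two of us}}
\label{sec:pairs}

The first lemma of this section is a two-speed counterpart of Lemma~3.1 in~\cite{k}. On the lattice it is elementary.

\begin{lemma}
\label{lem:pair}
Let $X$ and $X'$ be independent walks with generators $a \Delta$ and $b \Delta$, started at $x$ and $y$. Then
\begin{equation}
\label{eq:occupation}
 \ex \int_0^h \ind_{\{X(s) = X'(s)\}} ds = G_h(x - y) .
\end{equation}
Moreover,
\begin{equation}
\label{eq:generator}
 (a \Delta_x + b \Delta_y) G_h(x - y) = p_h(x - y) - \ind_{\{x = y\}} .
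\end{equation}
\end{lemma}

\begin{proof}
By symmetry and the semigroup property, $\sum_z p_{a s}(z - x) p_{b s}(z - y) = p_s(x - y)$, and we integrate this over $s$. The left-hand side of~\eqref{eq:generator} is $\Delta G_h(x - y)$, and $\Delta G_h = p_h - p_0$.
\end{proof}

We now stop a pair of particles at the first of their two annihilation times.

\begin{lemma}
\label{lem:overlap}
If $t \ge 1$ and $0 < h \le t$, then
\begin{equation}
\label{eq:overlap}
 \int_{2t}^{3t} \ex \bigl(A_s(0) \, (p_h * B_s)(0)\bigr) ds \le C \sqrt{t h} \, m_t^2 + C \sqrt{t g(t)} \, m_t^{3/2} .
\end{equation}
\end{lemma}

\begin{proof}
There are three steps.

\emph{Step 1.} Let $i$ be an $A$-particle and $j$ a $B$-particle, both alive at time $2t$, and let $\sigma = \min\{\tau_i, \tau_j, 3t\}$. We have $X_i(s) \ne X_j(s)$ for $s < \sigma$. Since $G_h \ge 0$, Dynkin's formula and~\eqref{eq:generator} give
\[
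 \ex \biggl( \int_{2t}^\sigma p_h(X_i(s) - X_j(s)) ds \biggm| \F_{2t} \biggr) \le \ex \bigl( G_h(X_i(\sigma) - X_j(\sigma)) \bigm| \F_{2t} \bigr) .
\]
Sum over all such pairs with $X_i(0) = 0$, and take the expectation. By mass transport, on the left we obtain the left-hand side of~\eqref{eq:overlap}, which we denote by $J$.

For a particle $i$ of either type, alive at time $t$, let $\mathscr O_i$ be the set of particles of the opposite type alive at time $t$, and let
\[
 V_i = \sup_{2t \le s \le 3t} \sum_{j \in \mathscr O_i} G_h(X_i(s) - X_j(s)) .
\]
The time $\sigma$ is equal to $\min\{\tau_i, 3t\}$ or to $\min\{\tau_j, 3t\}$. We charge the term $G_h(X_i(\sigma) - X_j(\sigma))$ to $i$ in the former case, and to $j$ otherwise. The total charged to a particle $i$ is at most $V_i$. Thus, by mass transport,
\begin{equation}
\label{eq:j}
 J \le \ex \sum_{i : \, \tau_i > t, \, X_i(t) = 0} V_i .
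\end{equation}

\emph{Step 2.} In this step we condition on $\F_t$, we fix a particle $i$ which appears in~\eqref{eq:j}, and we write $Y = Y_t(0)$. For $r \in [2t, 3t]$ let
\[
 L_j = \int_r^{r + 2h} \ind_{\{X_i(s) = X_j(s)\}} ds , \qquad L = \sum_{j \in \mathscr O_i} L_j .
\]
Given $X_i$, the variables $L_j$ are independent, and by~\eqref{eq:free} and~\eqref{eq:y},
\[
 \ex (L \mid X_i) \le C Y \int_r^{r + 2h} e^{|X_i(s)| / \sqrt{t}} ds .
\]
In view of~\eqref{eq:exp}, this implies that $\ex L \le C h Y$ and $\sum_{j \ne j'} \ex (L_j L_{j'}) \le C h^2 Y^2$. The Markov property and~\eqref{eq:occupation} give $\ex L_j^2 \le 2 g(2h) \ex L_j$. Also, $g(2h) \le 2 g(t)$, because $p_s(0)$ is decreasing. Hence
\[
 \ex L^2 \le C h^2 Y^2 + C h g(t) Y .
\]
Another application of~\eqref{eq:occupation} shows that for $r \le s < r + h$,
\[
 \sum_{j \in \mathscr O_i} G_h(X_i(s) - X_j(s)) \le \ex (L \mid \F_s) .
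\]
By right-continuity and Fatou's lemma, this holds for all such $s$ simultaneously. We cover $[2t, 3t]$ with at most $2t / h$ intervals $[r, r + h)$, and we use Doob's inequality in each of them. The result is $\ex V_i^2 \le C t h Y^2 + C t g(t) Y$. With the conditioning displayed again,
\begin{equation}
\label{eq:v}
 \ex (V_i \mid \F_t) \le C \sqrt{t h} \, Y_t(0) + C \sqrt{t g(t)} \, Y_t(0)^{1/2} .
\end{equation}

\emph{Step 3.} Let $\theta \in \{\tfrac12, 1\}$. The expectation of $(A_t(x) + B_t(x)) Y_t(x)^\theta$ does not depend on $x$. Averaging it over $|x| \le \sqrt{t}$ and using~\eqref{eq:y}, we find that
\[
 \ex \bigl( (A_t(0) + B_t(0)) Y_t(0)^\theta \bigr) \le C \, \ex Y_t(0)^{1 + \theta} \le C m_t^{1 + \theta} .
\]
Together with~\eqref{eq:j} and~\eqref{eq:v}, this proves the lemma.
\end{proof}

The function $g(t)$ is $O(\sqrt{t})$ for $d = 1$, $O(\log t)$ for $d = 2$, and bounded for $d \ge 3$. Therefore, as $t \to \infty$,
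\begin{equation}
\label{eq:g}
 t^{d/4 - 1} g(t) \text{ tends to zero if $d \le 3$, and stays bounded if $d = 4$.}
\end{equation}
The next lemma is the a priori bound needed for compactness.

\begin{lemma}
\label{lem:apriori}
For $t \ge 1$ we have $m_t \le C t^{-d/4}$.
\end{lemma}

\begin{proof}
Let $h = \delta t$ with $0 < \delta \le 1$, and let $2t \le s \le 3t$. By translation invariance and the symmetry of $p_{h/2}$,
\[
 \ex \bigl(A_s(0) \, (p_h * B_s)(0)\bigr) = \ex \bigl((p_{h/2} * A_s)(0) \, (p_{h/2} * B_s)(0)\bigr) .
\]
Each factor on the right has mean $\rho_s$. By~\eqref{eq:heat} and Lemma~\ref{lem:fluct} (with $3t$ in place of $t$), its standard deviation is at most $C_\delta t^{-d/4}$. The expectation is thus at least $\rho_{3t}^2 - C_\delta t^{-d/2}$. If $y_t = t^{d/4} m_t$, then~\eqref{eq:overlap} and~\eqref{eq:g} lead to
\[
 y_{3t}^2 \le C \sqrt{\delta} \, y_t^2 + C y_t^{3/2} + C_\delta .
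\]
We fix $\delta$ so that $C \sqrt{\delta} \le \tfrac14$, and we get $y_{3t}^2 \le \tfrac12 y_t^2 + C$. Hence $y_t$ is bounded along $t = 3^n$, and it remains to recall that $m_t$ is decreasing.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:overlap}]
By the last two lemmas, the expression under the limits is at most $C \sqrt{\delta} + C (t^{d/4 - 1} g(t))^{1/2}$. Now use~\eqref{eq:g}.
\end{proof}

In dimension four we need a local version of~\eqref{eq:heuristic}. Let $E = (0, \infty) \times \R^d$. Let $R^T$ be the measure on $E$ with an atom of mass $T^{-d/4}$ at $(s / T, x / \sqrt{T})$ for each annihilation that takes place at time $s$ and site $x$. For $\psi \in C_c^\infty(E)$ we write
\begin{equation}
\label{eq:i}
 I^T_\delta(\psi) = \int_0^\infty \sum_x \psi(t, x / \sqrt{T}) \, A_{T t}(x) \, (p_{\delta T} * B_{T t})(x) dt .
\end{equation}

\begin{lemma}
\label{lem:action}
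If $d = 4$, $\psi \in C_c^\infty(E)$ and $0 < \delta \le 1$, then
\[
 \limsup_{T \to \infty} \ex \bigl| g(\delta T) \langle R^T, \psi \rangle - I^T_\delta(\psi) \bigr| \le C_\psi \sqrt{\delta} .
\]
\end{lemma}

\begin{proof}
In this proof constants may depend on $\psi$, and $T$ is large. Let $h = \delta T$ and $\psi_T(s, x) = \psi(s / T, x / \sqrt{T})$. Let $\Lambda$ be the set of $(s, x) \in (0, \infty) \times \Z^4$ such that $(s, x)$ or some $(s, x + e)$ with $|e| = 1$ lies in the support of $\psi_T$. The volume of $\Lambda$ is at most $C T^3$, and on $\Lambda$ the time $s$ is comparable to $T$.

\emph{Step 1.} We record two groups of estimates. Let $s$ be comparable to $T$, let $k \le 3$, and let $x_1, \ldots, x_k$ be any sites. Conditioning on $\F_{s/2}$ and using independence of the walks, \eqref{eq:free}, \eqref{eq:y} and Lemma~\ref{lem:apriori}, we obtain
\begin{equation}
\label{eq:tuples}
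 \ex \sum_{\substack{i_1, \ldots, i_k \\ \text{distinct}}} \prod_{l = 1}^k \ind_{\{\tau_{i_l} > s, \, X_{i_l}(s) = x_l\}} \le C \, \ex \prod_{l = 1}^k Y_{s/2}(x_l) \le C T^{-k} .
\end{equation}
Next, let
\[
 \Gamma(z) = \sum_{|e| = 1} |G_h(z + e) - G_h(z)| + T^{-1/2} G_h(z) .
\]
We have $\sum_z G_h(z) = h$ and $G_h \le g(\infty)$. The kernel $p_s$ is a product of unimodal one-dimensional kernels, so $\sum_z |p_s(z + e) - p_s(z)| \le C s^{-1/2}$. Finally, $-\sum_z G_h(z) \Delta G_h(z) \le g(h)$. These facts imply that
\begin{equation}
\label{eq:gamma}
 \sum_z \Gamma(z) \le C \sqrt{h} , \qquad \sum_z \Gamma(z)^2 \le C .
\end{equation}

\emph{Step 2.} Let $\Psi(s, x, y) = \psi_T(s, x) G_h(x - y)$. By~\eqref{eq:generator}, for $x \ne y$,
\[
 (\partial_s + a \Delta_x + b \Delta_y) \Psi(s, x, y) = \psi_T(s, x) p_h(x - y) + r(s, x, y) ,
\]
where
\begin{align*}
 r(s, x, y) & = (\partial_s + a \Delta) \psi_T(s, x) \, G_h(x - y) \\
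 & \quad + a \sum_{|e| = 1} \bigl(\psi_T(s, x + e) - \psi_T(s, x)\bigr) \bigl(G_h(x + e - y) - G_h(x - y)\bigr) .
\end{align*}
Thus $|r(s, x, y)| \le C T^{-1/2} \ind_\Lambda(s, x) \Gamma(x - y)$. For an $A$-particle $i$ and a $B$-particle $j$ we write Dynkin's formula for $\Psi(s, X_i(s), X_j(s))$, stopped at $\sigma_{ij} = \min\{\tau_i, \tau_j\}$, with the convention that $\Psi = 0$ at $s = \infty$. The sum over all pairs reads
\begin{equation}
\label{eq:dynkin}
\begin{aligned}
 & \sum_{i, j} \Psi(\sigma_{ij}, X_i(\sigma_{ij}), X_j(\sigma_{ij})) \\
 & \qquad = T I^T_\delta(\psi) + \int_0^\infty \sum_{x, y} r(s, x, y) A_s(x) B_s(y) ds + M ,
\end{aligned}
\end{equation}
where $M$ is the sum of the terminal values of the martingales. By~\eqref{eq:tuples} and the bounds below, all the sums converge absolutely in $L^1(\pr)$.

\emph{Step 3.} Pairs which annihilate each other contribute exactly $T g(h) \langle R^T, \psi \rangle$ to the left-hand side of~\eqref{eq:dynkin}. In any other nonzero term, one particle of the pair is annihilated at some time $s$ and site $x$, while the other one is alive at a site $z$. Such a term is bounded by $(|\psi_T(s, x)| + |\psi_T(s, z)|) G_h(x - z)$. It arises when three distinct living particles are at $x$, at a neighbour of $x$ and at $z$, and the second one jumps to $x$, which happens at rate at most one. By~\eqref{eq:tuples}, the sum of the absolute values of these terms has mean at most $C T^3 h T^{-3} = C \delta T$.

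By~\eqref{eq:tuples} and~\eqref{eq:gamma}, the $L^1$ norm of the integral in~\eqref{eq:dynkin} is at most
\[
 C T^3 \, T^{-2} \, T^{-1/2} \sqrt{h} = C \sqrt{\delta} \, T .
\]
A jump of one particle of a pair located at $(x, y)$ changes $\Psi$ by at most $C \ind_\Lambda(s, x) \Gamma(x - y)$. Martingales which correspond to disjoint pairs have no common jumps, and so they are orthogonal. Considering separately identical pairs and pairs which share one particle, we get
\[
 \ex M^2 \le C T^3 \Bigl( T^{-2} \sum_z \Gamma(z)^2 + T^{-3} \Bigl( \sum_z \Gamma(z) \Bigr)^2 \Bigr) \le C T ,
\]
first for finite families of pairs, and then in general by Fatou's lemma. It remains to divide~\eqref{eq:dynkin} by $T$.
\end{proof}

\section{\uppercase{From a distance}}
\label{sec:limits}

We turn to the limit points of the rescaled system. For $f \in C_c^\infty(\R^d)$, let
\[
 \Delta^T f(x) = T \sum_{|e| = 1} \bigl(f(x + e / \sqrt{T}) - f(x)\bigr) ,
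\]
so that $\Delta^T f \to \Delta f$ uniformly. Dynkin's formula for single particles, stopped at their annihilation times, gives
\begin{equation}
\label{eq:linear}
 \langle A^T_t, f \rangle - \langle A^T_s, f \rangle = a \int_s^t \langle A^T_r, \Delta^T f \rangle dr - \int_{(s, t] \times \R^d} f \, dR^T + M^T_t - M^T_s
\end{equation}
for $0 \le s \le t$. Here $M^T$ is a martingale started at zero, and by Lemma~\ref{lem:apriori},
\begin{equation}
\label{eq:mart}
 \ex \sup_{s \le t} (M^T_s)^2 \le \frac{C_f}{T} \int_0^{T t} \rho_r dr \to 0 \qquad \text{as $T \to \infty$.}
\end{equation}
The same formulae hold for $B^T$, with $b$ in place of $a$ and with the same measure $R^T$. Let $K(x, r)$ denote the open ball in $\R^d$. By~\eqref{eq:y} and Lemma~\ref{lem:apriori},
\begin{equation}
\label{eq:balls}
 \bigl\| (A^T_s + B^T_s)(K(x, 2 \sqrt{t})) \bigr\|_8 \le C t^{d/4} \qquad \text{for $t / 2 \le s \le 3 t$, $T t \ge 2$.}
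\end{equation}

Fix a sequence $(f_n)$ which is dense in $C_c^\infty(\R^d)$, in the sense that every test function is the limit of a sequence of its terms. By Lemma~\ref{lem:apriori}, the mean of $R^T$ is bounded on compact subsets of $E$. Formulae~\eqref{eq:linear}--\eqref{eq:balls} show that on a compact interval in $(0, \infty)$, the process $\langle A^T_t, f_n \rangle$ is the sum of a vanishing martingale and a process whose initial value and total variation have bounded means. By Helly's theorem, it is tight in $L^1_{\mathrm{loc}}((0, \infty))$. Thus the collection
\begin{equation}
\label{eq:collection}
 \bigl( W^T, \, R^T, \, (\langle A^T_\cdot, f_n \rangle)_n, \, (\langle B^T_\cdot, f_n \rangle)_n \bigr)
\end{equation}
is tight in a Polish space. In the rest of this section $T$ runs through a sequence along which~\eqref{eq:collection} converges in law. By Skorokhod's theorem, we may assume that it converges almost surely. The limit consists of a white noise $W$, a nonnegative Radon measure $R$ on $E$, and nonnegative Radon measures $\alpha_t$, $\beta_t$ on $\R^d$, defined for almost every $t$. The convergence $(A^T_t, B^T_t) \to (\alpha_t, \beta_t)$ holds in the vague topology, locally in measure with respect to $dt \times \pr$. Testing~\eqref{eq:linear} against smooth functions of time, we find that almost surely
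\begin{equation}
\label{eq:sub}
 \partial_t \alpha - a \Delta \alpha = \partial_t \beta - b \Delta \beta = -R
\end{equation}
in the sense of distributions in $E$.

\begin{lemma}
\label{lem:bounds}
The measures $\alpha_t(dx) dt$ and $\beta_t(dx) dt$ have locally bounded densities $\alpha(t, x)$ and $\beta(t, x)$, with spatial gradients in $L^2_{\mathrm{loc}}(E)$. If $N(t, x)$ is the essential supremum of $\alpha + \beta$ over $[t, 2t] \times K(x, \sqrt{t})$, then
\begin{equation}
\label{eq:sup}
 \|N(t, x)\|_8 \le C t^{-d/4} .
\end{equation}
If $\gamma > 5 d / 16$, then almost surely $t^\gamma (\alpha + \beta)(t, x) / (1 + |x|)$ is essentially bounded on $(0, n] \times \R^d$ for every $n$.
\end{lemma}

\begin{proof}
By~\eqref{eq:sub}, space-time mollifications of $\alpha$ and $\beta$ are smooth nonnegative subsolutions of heat equations with constant coefficients. We apply the mean value inequality to them, and we remove the mollification. This shows that locally bounded densities exist, and that
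\[
 N(t, x) \le C t^{-1 - d/2} \int_{t/2}^{3t} (\alpha_s + \beta_s)(K(x, 2 \sqrt{t})) ds .
\]
Now~\eqref{eq:sup} follows from~\eqref{eq:balls} and Fatou's lemma. Let $\tilde\alpha$ be a mollification of $\alpha$ and let $\chi \in C_c^\infty(E)$. Multiplying $\partial_t \tilde\alpha \le a \Delta \tilde\alpha$ by $\chi^2 \tilde\alpha$ and integrating by parts, we get
\[
 \int_E \chi^2 |\nabla \tilde\alpha|^2 \le C_\chi \sup_{\operatorname{supp} \chi} \tilde\alpha^2 .
\]
Hence $\nabla \alpha \in L^2_{\mathrm{loc}}(E)$, and the same is true of $\nabla \beta$.

For the last claim, let $t$ run through the integer powers of two which do not exceed $n$, and let $x$ run through $\tfrac12 \sqrt{t} \, \Z^d$. The corresponding cylinders cover $(0, n] \times \R^d$, and
\[
 \ex \sum_t \sum_x \biggl( \frac{t^\gamma N(t, x)}{1 + |x|} \biggr)^8 \le C_n \sum_t t^{8 \gamma - 2 d - d/2} < \infty . \qedhere
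\]
\end{proof}

We write $u = \alpha - \beta$.

\begin{lemma}
\label{lem:reaction}
The fields $\alpha$ and $\beta$ have locally H\"older continuous versions. If $d \le 3$, then $\alpha = u^+$, $\beta = u^-$, and $\partial_t u = \Delta \ph(u)$ in the sense of distributions in $E$. If $d = 4$, then $\alpha$ and $\beta$ are smooth and satisfy~\eqref{eq:system}.
\end{lemma}

\begin{proof}
\emph{Step 1.} Formula~\eqref{eq:i} can be written as
\[
 I^T_\delta(\psi) = \int_0^\infty \iint \psi(t, x) \, T^{d/2} p_{\delta T}\bigl(\sqrt{T} (x - y)\bigr) A^T_t(dx) B^T_t(dy) dt .
\]
By the local limit theorem, the kernel in this integral converges uniformly to the kernel of $Q_\delta$. By~\eqref{eq:heat}, it is bounded by $C_\delta e^{-|x - y|}$. According to~\eqref{eq:balls}, the masses given by $A^T_t$ and $B^T_t$ to unit balls are bounded in $L^8(\pr)$, uniformly in the centre and locally uniformly in $t$. So the inner double integral is uniformly integrable, and the contribution of large $|y|$ is uniformly small. Consequently,
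\begin{equation}
\label{eq:product}
 I^T_\delta(\psi) \to \int_E \psi \, \alpha \, Q_\delta \beta \qquad \text{in $L^1(\pr)$,}
\end{equation}
where $Q_\delta$ acts on the spatial variable. By Lemma~\ref{lem:bounds} and dominated convergence, as $\delta \to 0$ the right-hand side tends almost surely to $\int_E \psi \alpha \beta$.

\emph{Step 2.} Let $d \le 3$, and let $\psi \ge 0$ be supported in $(2t, 3t) \times \R^d$ for some $t > 0$. Proposition~\ref{prop:overlap} shows that $\limsup_T \ex I^T_\delta(\psi)$ tends to zero with $\delta$. By Step~1 and Fatou's lemma, $\ex \int_E \psi \alpha \beta = 0$. Thus $\alpha \beta = 0$ almost everywhere, which means that $\alpha = u^+$ and $\beta = u^-$. By~\eqref{eq:sub} and the chain rule for Sobolev functions,
\[
 \partial_t u = \Delta \ph(u) = \operatorname{div}(k \nabla u) , \qquad \text{where } k = a \ind_{\{u > 0\}} + b \ind_{\{u \le 0\}} .
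\]
The De Giorgi--Nash theorem states that if $k$ is measurable and bounded between two positive constants, then every locally bounded weak solution of this equation with $\nabla u \in L^2_{\mathrm{loc}}$ has a locally H\"older continuous version; see Section~III.10 in~\cite{lsu}.

\emph{Step 3.} Let $d = 4$. By Lemma~\ref{lem:action}, Step~1 and Fatou's lemma, $g(\infty) \langle R, \psi \rangle = \int_E \psi \alpha \beta$ almost surely for each $\psi$. Hence $R$ has density $\kappa \alpha \beta$, and~\eqref{eq:sub} becomes~\eqref{eq:system}. Since $\alpha$ and $\beta$ are locally bounded, repeated use of interior regularity for the heat equation shows that they are smooth.
\end{proof}

We use the continuous versions from now on.

\begin{lemma}
\label{lem:initial}
If $d \le 3$, then $u$ is almost surely an admissible solution of~\eqref{eq:stefan}. If $d = 4$, then $(\alpha, \beta)$ is a strictly positive admissible solution of~\eqref{eq:system}.
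\end{lemma}

\begin{proof}
Subtract from~\eqref{eq:linear}, with $s = 0$, its analogue for $B^T$. The measure $R^T$ cancels, and by~\eqref{eq:mart},
\[
 \langle A^T_t - B^T_t - W^T, f \rangle - \int_0^t \langle a A^T_r - b B^T_r, \Delta^T f \rangle dr \to 0 \qquad \text{in $L^2(\pr)$.}
\]
The integrand has mean zero, because the sum of $\Delta^T f$ over $T^{-1/2} \Z^d$ vanishes. By Lemma~\ref{lem:fluct}, with $T$ in place of $t$, its $L^2$ norm is at most $C_f$ for $r \le 1$. Fatou's lemma gives
\begin{equation}
\label{eq:initial}
 \| \langle u(t, \cdot), f \rangle - \langle W, f \rangle \|_2 \le C_f \, t ,
\end{equation}
first for almost every $t \in (0, 1]$, and then, by continuity, for all of them.

Let $d \le 3$. Then $5 d / 16 < 1$, so Lemma~\ref{lem:bounds} provides the required growth bound with $\gamma < 1$. By Lemma~\ref{lem:reaction},
\[
 \langle u(t, \cdot), f \rangle = \langle u(s, \cdot), f \rangle + \int_s^t \langle \ph(u(r, \cdot)), \Delta f \rangle dr .
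\]
We let $s \to 0$ and use~\eqref{eq:initial}. This shows that almost surely~\eqref{eq:weak} holds for all $t$ and all $f = f_n$, and hence for all test functions.

For $d = 4$, admissibility follows from~\eqref{eq:initial} and Lemmas~\ref{lem:bounds} and~\ref{lem:reaction}. If $\alpha(t, x) = 0$ at some point, then by the strong maximum principle $\alpha$ vanishes in $(0, t] \times \R^4$. By~\eqref{eq:initial}, almost surely on this event $W$ is a nonpositive distribution. Thus the event has probability zero. The argument for $\beta$ is the same.
\end{proof}

\section{\uppercase{Only you}}
\label{sec:unique}

It remains to show that the limit is determined by the noise. For $d \le 3$ this is a deterministic statement.

\begin{lemma}
\label{lem:unique}
For any distribution $W$, problem~\eqref{eq:stefan} has at most one admissible solution.
\end{lemma}

\begin{proof}
Given two admissible solutions $u$ and $u'$, let
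\[
 H(t, x) = \int_0^t \bigl(\ph(u(s, x)) - \ph(u'(s, x))\bigr) ds .
\]
Since $\gamma < 1$, the function $H$ is continuous on $[0, \infty) \times \R^d$, it vanishes at $t = 0$, and $H(t, x) / (1 + |x|)$ is bounded on each strip $[0, n] \times \R^d$. By~\eqref{eq:weak}, for $t > 0$ we have $\Delta H(t, \cdot) = (u - u')(t, \cdot)$ in the sense of distributions. The right-hand side is locally H\"older continuous, so $H(t, \cdot)$ is of class $C^2$. As $\ph$ is increasing and its Lipschitz constant is less than one,
\begin{equation}
\label{eq:barenblatt}
 \partial_t H = \ph(u) - \ph(u') \le (u - u')^+ = (\Delta H)^+
\end{equation}
at every point of $E$.

Let $\eps > 0$, and suppose that $H(t, x) - \eps (|x|^2 + (2 d + 1) t)$ is positive somewhere in $[0, n] \times \R^d$. Then it attains its maximum over this strip at a point with $t > 0$. At that point $\partial_t H \ge (2 d + 1) \eps$ and $\Delta H \le 2 d \eps$, contrary to~\eqref{eq:barenblatt}. Letting $\eps \to 0$, we get $H \le 0$. By symmetry $H = 0$, and so $u - u' = \Delta H = 0$.
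\end{proof}

In dimension four $t^{-d/4}$ is not integrable at zero. For equal rates we use instead the damping produced by the reaction.

\begin{lemma}
\label{lem:unique:four}
Let $d = 4$ and $a = b$. Every admissible solution of~\eqref{eq:system} satisfies
\begin{equation}
\label{eq:lower}
 (\alpha - \beta)(t, \cdot) = Q_{a t} W , \qquad \alpha + \beta \ge \frac{2}{\kappa t} .
\end{equation}
Two admissible solutions with the same $W$ are almost surely equal.
\end{lemma}

\begin{proof}
We use the following standard fact. If $z$ is a continuous subsolution of $\partial_t z = a \Delta z$ in $E$, with at most linear growth in $x$, locally uniformly in $t$, then $z(t, \cdot) \le Q_{a (t - s)} z(s, \cdot)$ for $0 < s < t$.

\emph{Step 1.} The field $z = \alpha - \beta - Q_{a t} W$ solves the heat equation, it grows at most linearly, and $\ex |z(t, x)| \le c / t$ for some constant $c$. Here we used the fact that $Q_{a t} W(x)$ is a centred Gaussian variable with variance $v (8 \pi a t)^{-2}$. Moreover, $\langle z(t, \cdot), f \rangle \to 0$ in probability as $t \to 0$ for every $f \in C_c^\infty(\R^4)$. Fix $t > 0$. Taylor's formula gives
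\[
 \langle z(s, \cdot), f \rangle = \langle z(t, \cdot), f - a (t - s) \Delta f \rangle + a^2 \int_s^t (r - s) \langle z(r, \cdot), \Delta^2 f \rangle dr .
\]
Since $r \, \ex |z(r, x)| \le c$, almost surely $r |z(r, x)| (1 + |x|)^{-5}$ is integrable over $(0, t) \times \R^4$. Thus, almost surely, $z(s, \cdot)$ converges to a tempered distribution as $s \to 0$, and this limit must be zero. Now $Q_{a (t - s)} f \to Q_{a t} f$ in the Schwartz class, and so $\langle z(t, \cdot), f \rangle = \langle z(s, \cdot), Q_{a (t - s)} f \rangle \to 0$. Hence $z = 0$, which is the first part of~\eqref{eq:lower}.

\emph{Step 2.} Let $u = \alpha - \beta$ and $S = \alpha + \beta$. Then $S \ge |u|$, and
\begin{equation}
\label{eq:s}
 \partial_t S = a \Delta S - \tfrac{\kappa}{2} (S^2 - u^2) .
\end{equation}
The function $y(t) = (1 / n + \kappa t / 2)^{-1}$ satisfies $y' = -\tfrac{\kappa}{2} y^2$ and $y \le n$. By~\eqref{eq:s}, $(y - S)^+$ is a bounded subsolution of the heat equation. Therefore, for $0 < s < t$,
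\[
 \ex (y(t) - S(t, x))^+ \le n \, \pr(|Q_{a s} W(0)| < n) .
\]
The right-hand side tends to zero as $s \to 0$. Thus $S \ge y$, and letting $n \to \infty$ we complete the proof of~\eqref{eq:lower}.

\emph{Step 3.} Let $S'$ correspond to another admissible solution with the same $W$, and hence with the same $u$. By~\eqref{eq:s}, the field $D = t^2 (S - S')$ satisfies
\[
 \partial_t D = a \Delta D - \Bigl( \frac{\kappa}{2} (S + S') - \frac{2}{t} \Bigr) D .
\]
The expression in brackets is nonnegative by~\eqref{eq:lower}, so $|D|$ is a subsolution of the heat equation. Hence
\[
 \ex |D(t, x)| \le s^2 \sup_{x'} \ex (S + S')(s, x') ,
\]
and the right-hand side is $O(s)$ as $s \to 0$. We conclude that $S = S'$.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:main} and~\ref{thm:four}]
The first part of Theorem~\ref{thm:four} was proved in Section~\ref{sec:limits}. Suppose that $d \le 3$, or that $d = 4$ and $a = b$.

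\emph{Step 1.} Consider two limit points $(W, \alpha, \beta)$ from Section~\ref{sec:limits}, possibly with the same law. Realise them with a common $W$, conditionally independently given $W$. By Lemma~\ref{lem:initial} and the two uniqueness lemmas, they are almost surely equal. Thus $(\alpha, \beta)$ is a measurable function of $W$, and this function does not depend on the subsequence. In particular, an admissible solution exists for almost every $W$. Moreover, the collection~\eqref{eq:collection}, with $R^T$ omitted, converges in law as $T \to \infty$.

\emph{Step 2.} By~\eqref{eq:balls}, first moments converge too. For $0 < s < t$ and $f \in C_c^\infty(\R^d)$ with integral one, we obtain
\[
 \lim_{T \to \infty} \int_s^t T^{d/4} \rho_{T r} dr = \int_s^t \int_{\R^d} f(x) \, \ex \alpha(r, x) dx dr ,
\]
and similarly for $\beta$. By~\eqref{eq:sup}, the functions $\ex \alpha(r, x)$ and $\ex \beta(r, x)$ are continuous. So they are equal and do not depend on $x$. Since $\rho$ is monotone, $T^{d/4} \rho_{T t} \to \ex \alpha(t, 0)$ for every $t > 0$. If $c = \ex \alpha(1, 0)$, then it follows that
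\begin{equation}
\label{eq:rho}
 \lim_{T \to \infty} T^{d/4} \rho_{T t} = \ex \alpha(t, x) = \ex \beta(t, x) = c \, t^{-d/4} .
\end{equation}
When $d = 4$, formula~\eqref{eq:lower} gives $2 c \ge \ex \max\{2 / \kappa, |Q_a W(0)|\} > 2 / \kappa$.

\emph{Step 3.} We pass to fixed times. Let $t > 0$, $0 < \eps \le 1$ and $f \in C_c^\infty(\R^d)$. By~\eqref{eq:linear} and~\eqref{eq:mart}, as $T \to \infty$,
\[
 \ex \biggl| \langle A^T_t, f \rangle - \frac{1}{\eps} \int_t^{t + \eps} \langle A^T_s, f \rangle ds \biggr| \le C_{f, t} \Bigl( \eps + T^{d/4} (\rho_{T t} - \rho_{T (t + \eps)}) \Bigr) + o(1) .
\]
By~\eqref{eq:rho}, the upper limit of the right-hand side is $O(\eps)$. The same holds for $B^T$. By Step~1, any finite family of such time averages converges in law, jointly with $W^T$, to the corresponding averages of $\alpha$ and $\beta$. These fields are continuous, so letting $\eps \to 0$ we obtain convergence of the finite-dimensional distributions.
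\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:density}]
The limit exists and is finite by~\eqref{eq:rho}. If it were zero, then $u = 0$ by~\eqref{eq:rho}, and $W = 0$ by~\eqref{eq:weak}, which is false. Since $\ph$ is positively homogeneous, $u / \sqrt{v}$ is the admissible solution started from the standard white noise $W / \sqrt{v}$. So the limit has the asserted form.

Let $a \ne b$, and suppose that $u$ is Gaussian. It is centred by~\eqref{eq:rho}, so $-u$ has the same law as $u$, and thus $-\partial_t u = \Delta \ph(-u)$. Adding the equation for $u$, we get $(a - b) \Delta |u| = 0$. By Liouville's theorem, $|u(t, \cdot)|$ is constant for each $t$, and by continuity so is $u(t, \cdot)$. Formula~\eqref{eq:weak} now says that $W$ is a constant function, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:local}]
Fix $\eps \in (0, \tfrac12)$, and consider the points $X_i(T) / T^{1/4}$ for all particles $i$ alive at time $(1 - \eps) T$, marked with their types. They include the points in the statement. The mean number of additional points in a bounded box $U$ is at most $C_U T^{d/4} (\rho_{(1 - \eps) T} - \rho_T)$, and by~\eqref{eq:rho} the limit of this bound is $O(\eps)$.

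Given $\F_{(1 - \eps) T}$, the points are independent, and each of them falls into $U$ with probability at most $C_{U, \eps} T^{-d/4}$. By the local limit theorem and~\eqref{eq:heat}, the conditional mean number of points of type $A$ in $U$ is
\[
 \sum_{x \in T^{1/4} U \cap \Z^d} (p_{a \eps T} * A_{(1 - \eps) T})(x) = |U| \, (Q_{a \eps} A^T_{1 - \eps})(0) + o(1)
\]
in $L^1(\pr)$, and similarly for type $B$. The convergence in Theorems~\ref{thm:main} and~\ref{thm:four} extends to Gaussian test functions by~\eqref{eq:balls}. The Poisson limit theorem now shows that the enlarged point processes converge in law to conditionally independent homogeneous Poisson processes, with intensities $(Q_{a \eps} \alpha(1 - \eps, \cdot))(0)$ and $(Q_{b \eps} \beta(1 - \eps, \cdot))(0)$. The fields $\alpha$ and $\beta$ are continuous and grow at most linearly, so as $\eps \to 0$ these intensities tend to $\alpha(1, 0)$ and $\beta(1, 0)$.
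\end{proof}

\end{document}
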